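\documentclass[10pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\p}{\partial}
\newcommand{\eps}{\epsilon}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\Ree}{Re}
\DeclareMathOperator{\Imm}{Im}

\title[Sharp Regularity of the Regular Free Boundary]{The Variable Coefficient Thin Obstacle Problem: Sharp Regularity of the Regular Free Boundary}
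\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine how the regular free boundary in the thin obstacle problem depends on the coefficients of a divergence form operator. The coefficients need not be symmetric, so the vanishing order may vary along the free boundary. For \emph{every} $s>0$, coefficients in the H\"older-Zygmund class $\CC^s$ give a $\CC^{s+1}$ free boundary. Coefficients in $W^{m,p}$ give a free boundary in the trace space $B^{m+1-2/p}_{p,p}$. Continuous, Dini continuous and analytic coefficients give Reifenberg flat, $C^1$ and analytic free boundaries, respectively. Examples show that the H\"older, Sobolev and Dini statements are optimal. We also prove the conjecture of Koch, R\"uland and Shi that the gain of three halves of a derivative with respect to an inhomogeneity cannot be improved. As an application, we obtain smoothness and analyticity of the regular free boundary for the half-Laplacian with critical drift.

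The main ingredients are a linearization which uses only the monotonicity of the variational inequality, and a choice of variables which removes the position and the amplitude of the solution at every scale.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In this article we study the free boundary of weak solutions to the \emph{thin obstacle} or \emph{Signorini problem}
\begin{equation}\label{eq:main}
\begin{split}
\dv(A\nabla w+F)&=0 \quad\mbox{in } B_1^+,\\
w\geq 0,\quad e_{n+1}\cdot A\nabla w\leq 0,\quad w\,(e_{n+1}\cdot A\nabla w)&=0\quad\mbox{on } B_1'.
\end{split}
\end{equation}
Here $n\geq2$, $B_1^+$ is the upper half of the unit ball in $\R^{n+1}$, and $B_1'$ is its flat face. The matrix field $A=(a^{ij})$ is continuous and uniformly elliptic. We do \emph{not} assume that it is symmetric. The vector field $F$ satisfies
\begin{equation}\label{eq:F}
F\in C^{0,\alpha}(B_1^+)\ \mbox{ for some }\alpha\in(0,1),\qquad F\cdot e_{n+1}=0\ \mbox{ on } B_1'.
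\end{equation}
The equation $\p_i(a^{ij}\p_jw)=f$ is included: we take $F=-\nabla z$, where $z$ solves $\Delta z=f$ with zero Neumann data on $B_1'$. A non-zero obstacle is treated by subtracting an extension of it whose conormal derivative vanishes.

The \emph{contact set} is $\Lambda_w:=\{x\in B_1':w(x)=0\}$, and the \emph{free boundary} $\Gamma_w$ is its boundary in $B_1'$. The \emph{vanishing order} at $x_0\in\Gamma_w$ is
\[
\kappa_w(x_0):=\liminf_{r\to0}\frac{\log\|w(x_0+r\,\cdot)\|_{L^2(B_1^+)}}{\log r}.
\]
We call $x_0$ \emph{regular} if $\kappa_w(x_0)<1+\alpha$ for some $\alpha$ as in \eqref{eq:F}. For $F=0$ this means $\kappa_w(x_0)<2$. If $A$ is symmetric and $F=0$, the regular points turn out to be those of vanishing order $3/2$, as in the usual definition.

Our starting point is the work of Koch, R\"uland and Shi \cite{KRS2}. For symmetric $A$ and $F=0$ they showed that the regular free boundary is $C^{1,1-\frac{n+1}{p}}$ if $A\in W^{1,p}$ with $n+1<p<\infty$, that it is $C^{k+1,\gamma}$ if $A\in C^{k,\gamma}$ with $k\geq1$ and $\gamma\in(0,1)$, and that it is analytic if $A$ is analytic. With an inhomogeneity $f$ they obtained a gain of three halves of a derivative over $f$, and conjectured that this gain is optimal.

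\subsection{Main results and ideas}

We write $\CC^s$ for the H\"older-Zygmund class. It equals $C^{k,\gamma}$ if $s=k+\gamma$ with $\gamma\in(0,1)$. Our first result covers all degrees of smoothness from continuity to analyticity.

\begin{thm}\label{thm:1}
Let $A$ be continuous and uniformly elliptic, let $w$ solve \eqref{eq:main} with $F=0$, and let $x_0$ be a regular point. Then in a neighborhood of $x_0$ all free boundary points are regular, and the following statements hold.
\begin{itemize}
\item[(i)] $\Gamma_w$ is Reifenberg flat with vanishing constant.
\item[(ii)] If $A$ is Dini continuous, then $\Gamma_w$ is a $C^1$ graph.
\item[(iii)] If $A\in\CC^s$ for some $s>0$, then $\Gamma_w$ is a $\CC^{s+1}$ graph.
\item[(iv)] If $A\in W^{m,p}$ with $m\in\mathbb N$, $1<p<\infty$ and $mp>n+1$, then $\Gamma_w$ is a $B^{m+1-2/p}_{p,p}$ graph.
\item[(v)] If $A$ is real analytic, then $\Gamma_w$ is real analytic.
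\end{itemize}
\end{thm}

In particular, $C^{0,\gamma}$ coefficients give a $C^{1,\gamma}$ free boundary with the \emph{same} exponent. For $m=1$, part (iv) gives $W^{2-2/p,p}(\R^{n-1})$, which is strictly smaller than $C^{1,1-\frac{n+1}{p}}$. For Lipschitz coefficients, part (iii) improves the class $C^{1,1-}$ of \cite{KRS2} to the Zygmund class $\CC^2$.

In the next result, $\kappa(A_0,\nu)\in(1,2)$ is the explicit number defined in \eqref{eq:kappa}. It equals $3/2$ for symmetric $A_0$.

\begin{thm}\label{thm:2}
Let $A$ be Dini continuous and uniformly elliptic, let $w$ solve \eqref{eq:main} with $F$ as in \eqref{eq:F}, and let $x_0$ be a regular point. Then near $x_0$ the free boundary is a $C^1$ graph of regular points, and $\kappa_w(x)=\kappa(A(x),\nu(x))$, where $\nu$ is the outer unit normal of $\Lambda_w$ in $B_1'$. Moreover:
\begin{itemize}
\item[(i)] If $A\in\CC^s$ and $F\in\CC^\sigma$ with $s,\sigma>0$, and if $\kappa_w\leq1+\sigma-s$ on $\Gamma_w$ near $x_0$, then $\Gamma_w$ is a $\CC^{s+1}$ graph near $x_0$.
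\item[(ii)] In particular, let $A\in\CC^s$ be symmetric and $\p_i(a^{ij}\p_jw)=f$. Then $\Gamma_w$ is a $\CC^{s+1}$ graph near $x_0$ if $s>\frac12$ and $f\in\CC^{s-1/2}$, or if $f\in L^p$ and $s=\frac12-\frac{n+1}{p}>0$.
\item[(iii)] If $A$ and $F$ are real analytic, then $\Gamma_w$ is real analytic near $x_0$.
\end{itemize}
\end{thm}

Part (ii) asks at least half a derivative less of $A$ than \cite[Theorem 2]{KRS2}. The following converse shows that the regularity in Theorem \ref{thm:1} (iii), (iv) and in Theorem \ref{thm:2} (ii) cannot be improved, and that the Dini condition cannot be weakened.

\begin{thm}\label{thm:3}
\begin{itemize}
\item[(i)] Every graph of class $\CC^{s+1}$, respectively $B^{m+1-2/p}_{p,p}$, is locally the regular free boundary of a solution with $F=0$ and symmetric $A\in\CC^s$, respectively $A\in W^{m,p}$. Here $s,m,p$ are as in Theorem \ref{thm:1}.
\item[(ii)] Let $\omega$ be a concave modulus of continuity with $\int_0^1\omega(t)\frac{dt}t=\infty$. There are a symmetric $A$ with modulus of continuity $O(\omega)$ and a solution with $F=0$ whose free boundary has no tangent plane at some regular point.
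\item[(iii)] Let $A=I$. For every $s>\frac12$ there is a solution with $\Delta w\in\CC^{s-1/2}$ and a regular point near which $\Gamma_w$ is not $\CC^{s'+1}$ for any $s'>s$. The same holds with $\Delta w\in L^p$ and $s=\frac12-\frac{n+1}p>0$.
\end{itemize}
\end{thm}

Part (iii) proves the conjecture of \cite{KRS2}. We do not address the optimality of Theorem \ref{thm:2} (i) for non-symmetric $A$.

For non-symmetric $A$, our higher regularity results seem to be new even for constant coefficients. This case contains the following nonlocal problem.

\begin{cor}\label{cor:drift}
Let $b\in\R^n$, let $\varphi\in C^{2,1}(\R^n)$ be bounded with $\{\varphi>0\}\Subset\R^n$, and let $u$ be the solution of
\[
\min\{(-\Delta)^{1/2}u+b\cdot\nabla u,\ u-\varphi\}=0\quad\mbox{in }\R^n
\]
which vanishes at infinity. Let $x_0$ be a free boundary point which is regular in the sense of \cite{FR}, so that $\sup_{B_r(x_0)}(u-\varphi)\geq cr^{1+\gamma}$ for some $c>0$, $\gamma<1$ and all small $r$. If $\varphi$ is smooth, respectively analytic, near $x_0$, then so is the free boundary.
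\end{cor}

Let us describe the proofs. The Hodograph-Legendre transform of \cite{KRS2} needs second derivatives of the solution, and it relies on the homogeneity being exactly $3/2$. Neither is available here, and we proceed differently.

\emph{Linearization by monotonicity.} We first prove an improvement of flatness for continuous coefficients. The compactness and the boundary conditions of the limit both come from testing two variational inequalities against each other. No frequency function or epiperimetric inequality is needed, and hence no symmetry.

\emph{Modulated variables.} For analytic coefficients we write the solution in polar coordinates around a center $G$, with an amplitude $e^\psi$. Both $G$ and $\psi$ depend on the point of the free boundary and on the scale. A varying homogeneity makes the tangential derivatives of $\psi$ grow logarithmically. However, $\psi$ enters the equation only through $r\nabla\psi$, which is bounded. The equation thus becomes an analytic map between Banach spaces. This yields the analyticity of the free boundary, and also its \emph{Lipschitz dependence} on the solution in every $C^\ell$ norm.

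\emph{Approximation by analytic solutions.} For rough data we compare $w$, at each scale, with a solution for polynomial coefficients. By the Lipschitz dependence, the errors can be summed without logarithmic loss. The result is a single pointwise estimate, Proposition \ref{prop:master}, from which all statements of finite smoothness follow.

\subsection{Literature and related results}

For the Laplacian, the optimal regularity of solutions and the $C^{1,\alpha}$ regularity of the regular free boundary were proved in \cite{AC}, \cite{ACS}. Smoothness is due to De Silva and Savin \cite{DS2}, and analyticity to Koch, Petrosyan and Shi \cite{KPS}. For symmetric Lipschitz and $W^{1,p}$ coefficients we refer to \cite{GPS}, \cite{KRS1}, \cite{KRS2}. For symmetric H\"older coefficients, R\"uland and Shi \cite{RS} and Jeon, Petrosyan and Smit Vega Garcia \cite{JPS} obtained a $C^{1,\gamma}$ free boundary for some small $\gamma$. Zhang \cite{Zh} proved $C^{2,\alpha}$ regularity by a boundary Harnack inequality. Harmonic functions in $C^1$ and $C^{1,\mathrm{Dini}}$ slit domains were recently studied in \cite{DHMT}. For the classical obstacle problem, results like Theorem \ref{thm:1} (i), (ii) are due to Blank \cite{Bl} and to Blank and Hao \cite{BH}.

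Fern\'andez-Real and Ros-Oton \cite{FR} treated the critical drift problem. They found that the homogeneity depends on the normal, and proved that the regular free boundary is $C^{1,\alpha}$ for some $\alpha>0$; see also \cite{FRS}. Higher regularity is known for symmetric nonlocal operators \cite{AR}, \cite{BRW} and for subcritical drift \cite{Ku}, where the homogeneity is constant. We are not aware of an earlier higher regularity result with varying homogeneity.

We borrow several ideas. Linearization at regular points was used by Andersson \cite{And} and in \cite{RS}. The classification in Lemma \ref{lem:class} follows the strategy of \cite{CRS}, \cite{FR}, with a barrier as in \cite{ACS}. The parameter trick of Section \ref{sec:param} is due to Angenent \cite{Ang}, and its use for this problem to \cite{KRS2}. Our linear estimates are proved by Simon's scaling method \cite{Si}. The summation in Section \ref{sec:rough} is modeled on Wang's proof of the Schauder estimates \cite{Wa}.

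\subsection{Outline of the article}

Section \ref{sec:prelim} introduces the model solutions and the linearized problem. In Section \ref{sec:flat} we prove flatness and $C^1$ regularity. Section \ref{sec:analytic} treats analytic coefficients. In Section \ref{sec:rough} we complete the proofs of Theorems \ref{thm:1} and \ref{thm:2} and of Corollary \ref{cor:drift}. Section \ref{sec:opt} contains the examples. The linear estimates are proved in the Appendix, Section \ref{sec:app}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Conventions and notation}

\begin{itemize}
\item We write $x=(x',x_{n+1})=(y,x_n,x_{n+1})$ and identify $\R^n$ with the \emph{thin space} $\{x_{n+1}=0\}$. Balls in $\R^n$ and $\R^{n-1}$ are denoted by $B_r'$ and $B_r''$. Cut-off and test functions need not vanish on the thin space.
\item $N_u(x_0,r):=\|u(x_0+r\,\cdot)\|_{L^2(B_1^+)}$ and $N_u(r):=N_u(0,r)$.
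\item $\osc_k(u;E)$ is the uniform distance on $E$ from $u$ to the polynomials of degree at most $k$. For $0<s<k+1$, a bounded function is locally in $\CC^s$ if and only if $\osc_k(u;B_r(x))\leq Cr^s$ locally uniformly in $x$; see \cite{Tr}.
\item $\omega$ denotes the modulus of continuity of $A$.
\end{itemize}

For $F\in L^2$ and $w\in H^1$ set $\mu_w(\phi):=\int(A\nabla w+F)\cdot\nabla\phi$. We call $w$ a \emph{solution} if $w\geq0$ on $B_1'$ and $\mu_w(v-w)\geq0$ for all $v\in H^1$ with $v\geq0$ on $B_1'$ and $v=w$ near $\p B_1$. Then $\mu_w$ is a nonnegative measure on $B_1'$, and $\mu_w(\chi w)=0$ for every cut-off function $\chi$. Under \eqref{eq:F}, for $x_0\in B_1'$ and $M>0$ the function $w(x_0+r\,\cdot)/M$ is a solution with data
\begin{equation}\label{eq:scale}
A(x_0+r\,\cdot),\qquad \frac rM\big(F(x_0+r\,\cdot)-F(x_0)\big).
\end{equation}
Indeed, a constant tangential vector does not contribute to $\mu_w$.

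We call $u$ a \emph{subsolution} if $\int A\nabla u\cdot\nabla\phi\leq0$ for all test functions $\phi\geq0$. By even reflection, the maximum principle, local boundedness and De Giorgi's oscillation lemma apply to subsolutions up to the thin space; see \cite[Chapter 8]{GT}. If $u$ is continuous and the inequality holds for all $\phi\ge0$ supported in $\{u>0\}$, then $u^+$ is a subsolution.

\begin{lem}\label{lem:basic}
\begin{itemize}
\item[(i)] If $w_1,w_2$ are solutions with the same $A$ and with fields $F_1,F_2$, then for every cut-off function $\chi$
\begin{multline*}
\int\chi^2|\nabla(w_1-w_2)|^2+\mu_{w_1}(\chi^2w_2)+\mu_{w_2}(\chi^2w_1)\\
\leq C\int|\nabla\chi|^2(w_1-w_2)^2+C\int\chi^2|F_1-F_2|^2 .
\end{multline*}
\item[(ii)] There is $\gamma>0$ such that every solution satisfies
\[
\|w\|_{H^1(B_{3/4}^+)}+\|w\|_{C^{0,\gamma}(B_{3/4}^+)}\leq C(\|w\|_{L^2(B_1^+)}+\|F\|_{L^\infty(B_1^+)}).
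\]
\end{itemize}
\end{lem}

\begin{proof}
Part (i) follows from ellipticity, Young's inequality and the identity
\[
(\mu_{w_1}-\mu_{w_2})(\chi^2(w_1-w_2))=-\mu_{w_1}(\chi^2w_2)-\mu_{w_2}(\chi^2w_1).
\]
Taking $w_2=0$ gives the $H^1$ bound. The H\"older bound is De Giorgi's argument. Up to the terms in $F$, the functions $(w-k)^+$, $k\geq0$, and $(k-w)^+$, $k\in\R$, are subsolutions. If $\sup w+\inf w\geq0$ on a half ball, the oscillation lemma applies at the middle level. Otherwise $w^-$ accounts for half of the oscillation, and its supremum drops by a fixed factor because it vanishes on the thin space.
\end{proof}

Hence a bounded sequence of solutions with uniformly convergent data has a subsequence which converges to a solution, locally uniformly and in $H^1_{loc}$.

\subsection{Model solutions and the linearized problem}

Let $A_0$ be a constant elliptic matrix and $\nu\in\R^n$ a unit vector. Let $\tau$ be the root of $(\nu+\tau e_{n+1})\cdot A_0(\nu+\tau e_{n+1})=0$ with $\Imm\tau>0$. The number $\gamma_0:=e_{n+1}\cdot A_0(\nu+\tau e_{n+1})$ has positive imaginary part. We set
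\begin{equation}\label{eq:kappa}
\kappa=\kappa(A_0,\nu):=1+\frac{\arg\gamma_0}{\pi},\qquad W_{A_0,\nu}:=\Imm(-\zeta)^{\kappa},\qquad\zeta:=x'\cdot\nu+\tau x_{n+1},
\end{equation}
where $\arg(-\zeta)\in[-\pi,0]$. The function $W=W_{A_0,\nu}$ solves $\dv(A_0\nabla W)=0$, and its conormal derivative is $-\kappa\Imm(\gamma_0(-\zeta)^{\kappa-1})$. On the thin space, $W>0$ and the conormal derivative vanishes where $x'\cdot\nu>0$. Where $x'\cdot\nu<0$, we have $W=0$ and the conormal derivative is negative. So $W$ is a solution. If $A_0$ is symmetric, then $\gamma_0$ is imaginary and $W=\Ree\zeta^{3/2}$.

We say that $v\in H^1_{loc}$ solves the \emph{linearized problem} if
\begin{equation}\label{eq:lin}
v=0\ \mbox{ on }\Lambda_W,\qquad\int A_0\nabla v\cdot\nabla\phi=0\ \mbox{ for all test functions $\phi$ vanishing near }\Lambda_W.
\end{equation}
By density, the identity extends to compactly supported $\phi\in H^1$ which vanish on $\Lambda_W$.

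The map $(c,t,\nu)\mapsto cW_{A_0,\nu}(\cdot-t\nu)$ is $C^1$ with values in $L^2_{loc}$. Let $\cV$ be the range of its differential at $(1,0,\nu)$. Its elements solve \eqref{eq:lin}. For $\nu=e_n$, a basis consists of $W$, $h:=\p_nW$ and
\[
Z_j=y_jh+\tilde Z_j(x_n,x_{n+1}),\qquad\tilde Z_j=O\big(|\zeta|^\kappa(1+|\log|\zeta||)\big),\qquad 1\leq j\leq n-1.
\]

\begin{lem}\label{lem:lin}
Let $\nu=e_n$.
\begin{itemize}
\item[(i)] Let $v$ solve \eqref{eq:lin} in $\R^{n+1}_+$, with $N_v(R)\leq CR^\mu$ for $R\geq1$ and some $\mu<\kappa+1$. Then $v\in\cV$. If $v$ is independent of $y$, then $v\in\operatorname{span}\{h,W\}$. If $\mu<\kappa$, then $v\in\R h$.
\item[(ii)] Let $v$ solve \eqref{eq:lin} in $B_1^+$. Then $\inf_{V\in\cV}N_{v-V}(r)\leq Cr^{\kappa+3/4}N_v(1/2)$ for $r\leq1/2$, where $C$ depends only on $n$ and the ellipticity constants.
\end{itemize}
\end{lem}

The proof is given in Section \ref{sec:app1}.

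\section{Flatness of the Regular Free Boundary}\label{sec:flat}

In this section we show that a solution is close to a model solution at some scale around a regular point, and that this persists at all smaller scales.

\subsection{Improvement of flatness}

\begin{lem}\label{lem:step}
There are $\rho\in(0,\frac14)$, $\eps_*>0$ and $C_*$, depending only on $n$ and the ellipticity constants, with the following property. Let $P=W_{A_0,\nu}(\cdot-t\nu)$ with $|t|\leq\eps_*$, or let $P=-x_{n+1}$. Let $w$ be a solution in $B_1^+$ with
\[
\|w-P\|_{L^2(B_1^+)}\leq\eps\leq\eps_*,\qquad\|A-A_0\|_{L^\infty}+\|F\|_{L^\infty}\leq\eps_*\eps.
\]
In the first case there are $c,t',\nu'$ with $|c-1|+|t'-t|+|\nu'-\nu|\leq C_*\eps$ and
\[
\Big\|\frac{w(\rho\,\cdot)}{c\rho^{\kappa(A_0,\nu')}}-W_{A_0,\nu'}\Big(\cdot-\frac{t'}\rho\nu'\Big)\Big\|_{L^2(B_1^+)}\leq\rho^{1/2}\eps.
\]
In the second case $\|w(\rho\,\cdot)/(c\rho)+x_{n+1}\|_{L^2(B_1^+)}\leq\rho^{1/2}\eps$ for some $c$ with $|c-1|\leq C_*\eps$.
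\end{lem}

\begin{proof}
\emph{Step 1: Linearization.} Let $w_k,A_k,F_k,A_{0,k},P_k,\eps_k$ satisfy the hypotheses with $\eps_*=1/k$. Along a subsequence $A_{0,k}\to A_0$ and $P_k\to P$, where $P=W_{A_0,\nu}$ or $P=-x_{n+1}$. We regard $P_k$ as a solution with coefficients $A_k$ and field $(A_{0,k}-A_k)\nabla P_k=o(\eps_k)$. By Lemma \ref{lem:basic} (i), the functions $v_k:=(w_k-P_k)/\eps_k$ are bounded in $H^1_{loc}$, and
\[
\mu_{P_k}(\chi^2w_k)+\mu_{w_k}(\chi^2P_k)\leq C_\chi\eps_k^2 .
\]
Let $v$ be a weak limit of the $v_k$. Then $N_v(1)\leq1$.

On a compact subset $E$ of the interior of $\Lambda_P$ we have $P_k=0$ and $\mu_{P_k}\geq c\,dx'$ for large $k$. Hence $\int_E|v_k|\,dx'\leq C\eps_k$, and $v=0$ on $E$. On a compact subset $E$ of $B_1'\cap\{P>0\}$ we have $\mu_{P_k}=0$ and $P_k\geq c$. Hence $\mu_{w_k}(E)/\eps_k\to0$. Thus $v$ solves \eqref{eq:lin} in the first case. In the second case it solves $\dv(A_0\nabla v)=0$ and vanishes on $B_1'$.

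\emph{Step 2: Conclusion.} In the first case, Lemma \ref{lem:lin} (ii) gives $V\in\cV$ with
\[
N_{v-V}(\rho)\leq C\rho^{\kappa+3/4}\leq\tfrac12\rho^{\kappa+1/2}
\]
for a universal $\rho$. The coordinates of $V$ are bounded by a universal constant, which fixes $C_*$. We shift the parameters $(1,t_k,\nu_k)$ of $P_k$ by $\eps_k$ times these coordinates. The resulting function $P_k'$ satisfies $(P_k'-P_k)/\eps_k\to V$ in $L^2$. Hence the conclusion holds for large $k$. In the second case we use $N_{v-c'x_{n+1}}(\rho)\leq C\rho^2$ in the same way. The lemma follows by contradiction.
\end{proof}

Decreasing $\eps_*$, we may assume that $|t'|/\rho\leq1$. Next we show that flatness determines the location of the contact set.

\begin{lem}\label{lem:contact}
For every $\eta>0$ there is $\delta>0$ such that the following holds. Let $w$ be a solution in $B_1^+$, with $F$ as in \eqref{eq:F} and
\[
\|w-P\|_{L^2(B_1^+)}+\|A-A_0\|_{L^\infty}+\|F\|_{C^{0,\alpha}}\leq\delta .
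\]
\begin{itemize}
\item[(i)] If $P=-x_{n+1}$, then $w=0$ on $B'_{1/2}$.
\item[(ii)] If $P=W_{A_0,\nu}(\cdot-t\nu)$ with $|t|\leq1$, then $w>0$ on $B'_{3/4}\cap\{x'\cdot\nu>t+\eta\}$ and $w=0$ on $B'_{3/4}\cap\{x'\cdot\nu<t-\eta\}$.
\end{itemize}
\end{lem}

\begin{proof}
(i) Fix $\eps\leq\eps_*$ so small that $|c-1|\leq C_*\eps$ implies $\rho^\alpha\leq c\leq2$. Let $x_1\in B'_{1/2}$ and rescale $B^+_{1/2}(x_1)$ to unit size. For small $\delta$ we can apply the second case of Lemma \ref{lem:step} indefinitely with this $\eps$. Indeed, by \eqref{eq:scale} the field after $j$ steps is bounded by $C\delta\rho^{j\alpha}/(c_1\cdots c_j)\leq C\delta$. Hence $N_w(x_1,\rho^j/2)\leq C(2\rho)^j\to0$, and $w(x_1)=0$.

(ii) Positivity follows by interpolating between $L^2$ and $C^{0,\gamma}$. Let $x_1\in B'_{3/4}$ with $x_1\cdot\nu<t-\eta$. At a small scale around $x_1$ which depends only on $\eta$, a multiple of the rescaled $P$ is as close to $-x_{n+1}$ as we wish. So (i) applies if $\delta$ is small.
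\end{proof}

\subsection{Blow-ups at regular points}

\begin{lem}\label{lem:class}
Let $w$ be a solution in $\R^{n+1}_+$ with constant coefficients $A_0$ and $F=0$. Assume that $w(0)=0$ and $N_w(R)\leq CR^\mu$ for $R\geq1$, where $\mu\in(1,2)$. Then $w=-cx_{n+1}$ or $w=cW_{A_0,\nu}(\cdot-t\nu)$, with $c,t\geq0$.
\end{lem}

\begin{proof}
If $\Lambda_w=\R^n$, the first alternative follows from Liouville's theorem for the Dirichlet problem. Otherwise we show that $\Lambda_w$ is a half-space $\{x'\cdot\nu\leq t\}$, that $w$ depends only on $x'\cdot\nu$ and $x_{n+1}$, and that $\p_\nu w$ is locally bounded. By Lemma \ref{lem:lin} (i), $w(\cdot+t\nu)$ is then a combination of $\p_\nu W_{A_0,\nu}$ and $W_{A_0,\nu}$. The boundedness of $\p_\nu w$ excludes the first of these.

The three properties are invariant under linear maps preserving $\R^{n+1}_+$. So we may assume that $w$ is harmonic and that the conormal derivative is $\p_{n+1}+b\cdot\nabla'$. Below, $e$ always denotes a vector in $\R^n$.

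\emph{Step 1: Convexity.} Tangential translates of $w$ are solutions. Lemma \ref{lem:basic} (i) therefore gives $\p_ew\in H^1_{loc}$ and $N_{\nabla\p_ew}(R)\leq CR^{\mu-2}$. Let $q$ be a harmonic polynomial which is nonnegative and has zero conormal derivative on the thin space. At points of the thin space where $(w(\cdot+te)-w)/t>q$, with $t>0$, we have $w(\cdot+te)>0$. So the positive part of the difference is a subsolution. Letting $t\to0$,
\begin{equation}\label{eq:sub}
(\p_ew-q)^+\ \mbox{ is a subsolution.}
\end{equation}
Taking $q=0$ gives $|\p_ew|\leq C(1+|x|)^{\mu-1}$. In the same way $u=(2w-w(\cdot+e)-w(\cdot-e))^+$ is a subsolution. Since $N_u(R)\leq CR^{\mu-2}\to0$, local boundedness gives $u=0$. Thus $w$ is convex in $x'$, and $\Lambda_w$ is a closed convex set containing $0$.

\emph{Step 2: A cone of monotonicity.} Suppose that the convex cone $\Lambda_\infty:=\bigcap_{R>0}\Lambda_w/R$ has empty interior. Then it lies in a hyperplane of $\R^n$ and has zero capacity. Fix $\mu'\in(\mu,2)$, and let $R_k$ maximize $R^{-\mu'}N_w(R)$ on $[k,\infty)$. A subsequence of $w(R_k\,\cdot)/N_w(R_k)$ converges to a solution $w_\infty$ with $w_\infty(0)=0$, $N_{w_\infty}(1)=1$ and growth at most $R^{\mu'}$. The measure $\mu_{w_\infty}$ is supported in $\Lambda_\infty$, so it vanishes.

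The second tangential derivatives of $w_\infty$ now solve the homogeneous conormal problem, and their averages decay at infinity. Hence they vanish. The trace of $w_\infty$ is then affine, nonnegative and zero at the origin, so it vanishes as well. Thus $w_\infty$ has zero Cauchy data, which is a contradiction.

Let $-e$ be an interior point of $\Lambda_\infty$. Every line $x'+te$ lies in $\Lambda_w$ for $t\ll0$. By convexity, $w$ is nondecreasing along it. The Phragm\'en-Lindel\"of principle, applied to $w(\cdot+te)-w$, gives $\p_ew\geq0$ in $\R^{n+1}_+$.

\emph{Step 3: Nonnegative tangential derivatives are proportional.} Let $u_1,u_2$ be two such derivatives with $u_i(e_{n+1})=1$. As positive harmonic functions in the half-space, they satisfy $u_i\geq cx_{n+1}$ in $B_4^+$ and $\|u_i\|_{L^1(B_4^+)}\leq C$. By \eqref{eq:sub}, $u_i\leq C$ in $B_3^+$. For $x_1\in B_1'$ let
\[
q:=|x'-x_1|^2-2x_{n+1}\,b\cdot(x'-x_1)-nx_{n+1}^2 .
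\]
On the upper half of $\p B_1(x_1)$ we have
\[
u_1-\lambda u_2+\eta q\geq cx_{n+1}-C\lambda+\eta(1-Cx_{n+1})\geq0,
\]
if first $\eta>0$ and then $\lambda>0$ are small universal constants. By \eqref{eq:sub} and the maximum principle, the left hand side is nonnegative in $B_1^+(x_1)$. Since $q\leq0$ on the vertical line through $x_1$, we obtain $u_1\geq\lambda u_2$ in $B_1'\times(0,1)$.

By scaling, $u_1/u_1(Re_{n+1})\geq\lambda u_2/u_2(Re_{n+1})$ in $B_R'\times(0,R)$. Exchanging $u_1,u_2$ and evaluating at $e_{n+1}$ gives $u_1(Re_{n+1})\geq\lambda u_2(Re_{n+1})$ for $R>1$. Hence $u_1\geq\lambda^2u_2$ everywhere. Let $t$ be maximal with $u_1\geq tu_2$. If $u_1-tu_2$ did not vanish, it would dominate a positive multiple of $u_2$, which is impossible. So $u_1=u_2$.

By Step 2, the derivatives $\p_ew$, $e\in\R^n$, thus span a one-dimensional space. The claimed properties follow.
\end{proof}

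Let $0$ be a regular point, and choose $\mu$ with $\max\{1,\kappa_w(0)\}<\mu<1+\alpha$. Then $r^{-\mu}N_w(r)$ is unbounded. Let $r_k$ maximize this quantity on $[1/k,1/2]$. Then $r_k\to0$, and $w_k:=w(r_k\,\cdot)/N_w(r_k)$ satisfies $N_{w_k}(R)\leq R^\mu$ for $1\leq R\leq1/(2r_k)$. The fields \eqref{eq:scale} tend to zero in $C^{0,\alpha}_{loc}$. A subsequence of $w_k$ therefore converges to a non-zero function as in Lemma \ref{lem:class}. Since $0\in\Gamma_{w_k}$, Lemma \ref{lem:contact} excludes both $-cx_{n+1}$ and $t>0$. So the limit is a multiple of some $W_{A(0),\nu}$ with $\kappa(A(0),\nu)\leq\mu$.

We rotate $\nu$ into $e_n$, and change $(x_n,x_{n+1})$ linearly, fixing the thin space, so that $\tau=i$. We write $A_*$ for the transformed matrix $A(0)$, and set $W:=W_{A_*,e_n}$ and $\kappa_*:=\kappa(A_*,e_n)<1+\alpha$. From now on constants may depend on $A_*$ and $\alpha$. After rescaling we may assume, with $\delta$ as small as we wish, that
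\begin{equation}\tag{N}\label{N}
\|w-W\|_{L^2(B_2^+)}+\|A-A_*\|_{L^\infty(B_2^+)}+\|F\|_{C^{0,\alpha}(B_2^+)}\leq\delta .
\end{equation}
If $A$ is Dini continuous, we may also assume that
\begin{equation}\tag{D}\label{D}
\int_0^1\omega(t)\,\frac{dt}t\leq\delta .
\end{equation}

\subsection{Iteration}

Let $\Gamma':=\Gamma_w\cap\{|y|\leq\frac12,\ |x_n|\leq\frac12\}$. For $x_0\in\Gamma'$ and $r\leq1$ we set
\[
M(x_0,r):=\frac{N_w(x_0,r)}{N_W(1)},\qquad w_{x_0,r}:=\frac{w(x_0+r\,\cdot)}{M(x_0,r)} .
\]

\begin{prop}\label{prop:flat}
For every $\eta>0$ there is $\delta>0$ such that the following holds. Assume \eqref{N}, and assume that $F=0$ or that \eqref{D} holds.
\begin{itemize}
\item[(i)] All points of $\Gamma'$ are regular. For $x_0\in\Gamma'$ there is a hyperplane of $\R^n$ through $x_0$ whose Hausdorff distance from $\Gamma_w$ in $B'_r(x_0)$ is $o(r)$, uniformly in $x_0$. The hyperplane may depend on $r$.
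\item[(ii)] Under \eqref{D}, $\Gamma'$ is the graph $x_n=g(y)$ of a function with $\|g\|_{C^1}\leq\eta$. Moreover $\kappa_w(x_0)=\kappa(A(x_0),\nu(x_0))$ and $\|w_{x_0,r}-W\|_{L^2(B_1^+)}\leq\eta$.
\item[(iii)] If in addition $A$ is H\"older continuous, then $M(x_0,r)\geq cr^{\kappa_w(x_0)}$ with $c>0$ independent of $x_0$ and $r$.
\item[(iv)] If $F=0$ and $\omega(t)\leq\delta t$, then $\|w_{x_0,r}-P\|_{L^2(B_1^+)}\leq\eta r^{1/2}$ for some $P$ of the form $cW_{A(x_0),\nu}(\cdot-t\nu)$.
\end{itemize}
\end{prop}

\begin{proof}
Fix $x_0\in\Gamma'$ and let $A_0:=A(x_0)$. Let $\vartheta:=1$ if $F=0$, and $\vartheta:=(1+\alpha-\kappa_*)/2$ otherwise. With a large constant $K$, set
\[
\eps_j:=K\sum_{i=0}^j\rho^{(j-i)/2}\big(\omega(\rho^i)+\delta\rho^{i\vartheta}\big).
\]
Then $\eps_j\leq C\delta$ and $\eps_j\to0$. Under \eqref{D} we also have $\sum_j\eps_j\leq C\delta$.

\emph{Step 1: Induction.} We construct $M_j,\nu_j,t_j$ such that $w_j:=w(x_0+\rho^j\,\cdot)/M_j$ and its field $F_j$ satisfy
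\[
\|w_j-W_{A_0,\nu_j}(\cdot-t_j\nu_j)\|_{L^2(B_1^+)}\leq\eps_j,\qquad\|F_j\|_{C^{0,\alpha}}\leq4\delta\rho^{j\vartheta},\qquad|t_j|\leq\eps_* .
\]
We start with $M_0=1$, $\nu_0=e_n$ and $t_0=-x_0\cdot e_n$. If the three bounds hold up to $j$, then Lemma \ref{lem:step} applies to $w_j$. It yields the first bound for $j+1$, with $|t_{j+1}|\leq1$ and
\begin{equation}\label{eq:Mj}
M_{j+1}=c_j\rho^{\kappa(A_0,\nu_{j+1})}M_j,\qquad|c_j-1|+|\nu_{j+1}-\nu_j|\leq C_*\eps_j .
\end{equation}
The second bound is trivial if $F=0$. Under \eqref{D} we have $|\nu_i-e_n|\leq C\delta$ for $i\leq j+1$. Hence $M_{j+1}\geq\frac12\rho^{(j+1)(\kappa_*+\vartheta)}$, and the second bound follows from \eqref{eq:scale}. The third bound follows from Lemma \ref{lem:contact} (ii), because $0\in\Gamma_{w_{j+1}}$. This argument also applies to $t_0$. It shows moreover that $t_j\to0$ as $j\to\infty$ and that $\sup_j|t_j|\to0$ as $\delta\to0$, uniformly in $x_0$.

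\emph{Step 2: Consequences.} By Lemma \ref{lem:contact} (ii), in $B'_{\rho^j/2}(x_0)$ a slab of width $o(\rho^j)$ around $x_0+\nu_j^\perp$ separates $\{w>0\}$ from $\{w=0\}$. Since $N_w(x_0,\rho^j)$ is comparable to $M_j$, \eqref{eq:Mj} gives $\kappa_w(x_0)\leq\limsup_j\kappa(A_0,\nu_j)$. This is less than $2$, and under \eqref{D} it is less than $1+\alpha$. This proves (i).

Under \eqref{D}, the $\nu_j$ converge uniformly in $x_0$ to some $\nu(x_0)$, and they stay close to $e_n$. By Lemma \ref{lem:contact} at unit scale, $\Gamma'$ lies in a thin slab around $\{x_n=0\}$ and meets every segment $\{y\}\times[-\frac12,\frac12]\times\{0\}$ with $|y|\le\frac12$. By the separation at smaller scales it meets each segment only once. The resulting graph is uniformly differentiable with normal $\nu(x_0)$, hence $C^1$. The rest of (ii) follows from Step 1, where intermediate scales are handled by the homogeneity of the model solutions.

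If $A$ is H\"older continuous, then $\eps_j$ decays geometrically. So $\sum_j|\kappa(A_0,\nu_j)-\kappa_w(x_0)|\leq C$, and \eqref{eq:Mj} gives (iii). In case (iv) we have $\eps_j\leq C\delta\rho^{j/2}$.
\end{proof}

This proves Theorem \ref{thm:1} (i), (ii) and the first assertion of Theorem \ref{thm:2}. By rescaling, (ii) and (iv) hold on any fixed ball $B_R^+$ for $r\leq1/R$, with $C_R\eta$ in place of $\eta$. Since $W$ is homogeneous and independent of $y$, part (ii) also implies, for small $\eta$,
\begin{equation}\label{eq:ratio}
\frac{M(x_1,r/2)}{M(x_0,r)}=2^{-\kappa_*}(1+O(\eta))\quad\mbox{if }|x_1-x_0|\leq\frac r2,\qquad M(x_0,r)\geq cr^{1+\alpha},
\end{equation}
for $x_0,x_1\in\Gamma'$.

\section{Analytic Coefficients}\label{sec:analytic}

This section contains the central estimate. We denote by $\|\cdot\|_\cO$ the supremum norm of holomorphic functions on the polydisc $\{x\in\mathbb C^{n+1}:|x_j|<200\}$.

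\begin{prop}\label{prop:analytic}
There is $\delta_1>0$ such that the following holds. Let $w$ be a solution in $B_{100}^+$ with $F=0$ and
\[
\|w-W\|_{L^2(B_{100}^+)}+\|A-A_*\|_\cO\leq\delta_1 .
\]
Then $\Gamma_w\cap\{|y|\leq4,\ |x_n|\leq4\}$ is the graph of a function $g$. In $B''_{1/4}$ it is smooth, and $|\p_e^\ell g|\leq C^{\ell+1}\ell!$ for all $\ell$ and all unit vectors $e$. For two such pairs $(w^0,A^0)$, $(w^1,A^1)$ and every $\ell$,
\begin{equation}\label{eq:stab}
\|g^0-g^1\|_{C^\ell(B''_{1/4})}\leq C_\ell\,\eps,\qquad\eps:=\|w^0-w^1\|_{L^2(B_{100}^+)}+\|A^0-A^1\|_\cO .
\end{equation}
\end{prop}

The graph property follows from Proposition \ref{prop:flat}, applied to a multiple of $w(50\,\cdot)$. In this section $\kappa=\kappa_*$, and $(r,\theta)$ are polar coordinates in the $(x_n,x_{n+1})$ half-plane. Thus
\[
W=r^\kappa U_*(\theta),\qquad U_*(\theta)=\sin(\kappa(\theta-\pi)),\qquad h=\kappa r^{\kappa-1}\sin((\kappa-1)(\pi-\theta)).
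\]
We note that $U_*(0)>0$, that $U_*$ vanishes at $\theta_0:=\pi-\pi/\kappa$, and that $h>0$ for $\theta<\pi$.

\subsection{Modulated variables}

We represent a solution $w$ by a triple $X[w]=(G,\psi,U)$ through
\begin{equation}\label{eq:rep}
w(y,\,G(y,r)+r\cos\theta,\,r\sin\theta)=e^{\psi(y,r)}U(y,r,\theta).
\end{equation}
The functions $G$ and $\psi$ are determined by the conditions
\begin{equation}\label{eq:gauge}
U(y,r,\theta_0)=0,\qquad U(y,r,0)=U_*(0).
\end{equation}
In particular $X[W]=X_*:=(0,\kappa\log r,U_*)$. We first justify this at unit scale. Let $Q:=\{|y|\leq\frac12,\ \frac12\leq r\leq2,\ 0\leq\theta\leq\pi\}$.

\begin{lem}\label{lem:local}
There is $\delta_2>0$ with the following property. Let $u^0,u^1$ be solutions in $B_8^+$ with $F=0$ and $\|u^i-W\|_{L^2(B_8^+)}+\|A^i-A_*\|_{C^6(B_8^+)}\leq\delta_2$. Then \eqref{eq:rep}, \eqref{eq:gauge} define a unique triple $X[u^i]$ on $Q$ with $|G|\leq r/4$. It satisfies $|G|\leq r/100$ and $U(\cdot,\pi)=0$, and
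\[
\|X[u^0]-X[u^1]\|_{C^4(Q)}\leq C\big(\|u^0-u^1\|_{L^2(B_8^+)}+\|A^0-A^1\|_{C^6(B_8^+)}\big).
\]
\end{lem}

\begin{proof}
By Lemma \ref{lem:contact}, in $B_6^+\cap\{r>1/8\}$ both functions satisfy the Dirichlet condition for $x_n<0$ and the conormal condition for $x_n>0$. By the Schauder estimates, the right hand side of the claimed inequality bounds $u^0-u^1$ in $C^6(B_5^+\cap\{r>1/4\})$. Likewise $u^i-W$ is $O(\delta_2)$ there. Since $h>0$, the implicit function theorem solves $u^i(y,G+r\cos\theta_0,r\sin\theta_0)=0$ uniquely, with Lipschitz dependence of $G\in C^4$ on $u^i\in C^6$. Then $\psi$ and $U$ are given by explicit formulas.
\end{proof}

\subsection{Function spaces}

Let $K_\lambda:=\{|y|\leq\lambda,\ 0<r\leq\lambda,\ 0\leq\theta\leq\pi\}$. From now on $\nabla$ applied to $G$, $\psi$ or a cut-off function is the gradient in $(y,r)$. We set $\cD:=(r\p_y,r\p_r,\p_\theta)$. For $f$ on $K_\lambda$ and for triples $X$ we define the rescalings
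\[
f^{y_0,r_0}(y,r,\theta):=f(y_0+r_0y,r_0r,\theta),\qquad X^{y_0,r_0}:=(r_0^{-1}G^{y_0,r_0},\psi^{y_0,r_0},U^{y_0,r_0}).
\]
The suprema below are taken over $|y_0|\leq\lambda$ and $0<r_0\leq\lambda$. Norms on $Q$ refer to the part of $Q$ on which the rescaled function is defined. Let
\[
\|f\|_{\cE^k}:=\sup\|f^{y_0,r_0}\|_{C^{k,1/2}(Q)},\qquad\|f\|_{\cA^k}:=\|f\|_{\cE^k}+\|r^{1/2}\p_yf\|_{\cE^k}.
\]
The spaces $\cA^k$ are Banach algebras, and $\cD$ maps $\cA^{k+1}$ boundedly into $\cA^k$. For triples we set
\begin{gather*}
|X|_0:=\|\nabla G\|_{C^{1,1/2}(Q)}+\|\nabla\psi\|_{C^{1,1/2}(Q)}+\|U\|_{C^{2,1/2}(Q)},\qquad|X|_1:=|X|_0+\|\psi\|_{L^\infty(Q)},\\
[X]_0:=\sup|X^{y_0,r_0}|_0,\qquad[X]_1:=\sup r_0^{1/2}|X^{y_0,r_0}|_1 .
\end{gather*}
Let $\cX(K_\lambda)$ be the Banach space of triples with $U=0$ for $\theta\in\{0,\theta_0,\pi\}$ and
\[
\|X\|_\cX:=\|G\|_{L^\infty}+\|r^{1/2}\psi\|_{L^\infty}+[X]_0+[\p_yX]_1<\infty .
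\]
This norm controls $G$, $\nabla G$ and $\cD\psi$ in $\cA^1$, and $U$ in $\cA^2$. It allows $\psi$ to grow like $|\log r|$. Finally, let $\cY:=\cA^0\times\cA^1$, where the second factor consists of functions on $\{\theta=0\}$.

\begin{lem}\label{lem:member}
Let $\eta>0$, and let $\delta_1$ be sufficiently small. For $w$ as in Proposition \ref{prop:analytic}, \eqref{eq:rep} and \eqref{eq:gauge} define a unique triple $X=X[w]$ on $K_3$ with $|G-g|\leq r/8$, and $\|X-X_*\|_{\cX(K_3)}\leq C\eta$. For two such solutions and some constant $\beta$,
\begin{equation}\label{eq:far}
\|X^0-X^1\|_{C^4(K_3\cap\{r\geq t\})}\leq Ct^{-\beta}\eps\qquad\mbox{for }0<t\leq1 .
\end{equation}
\end{lem}

\begin{proof}
Let $x_0=(y_0,g(y_0),0)$. By Proposition \ref{prop:flat} (ii), Lemma \ref{lem:local} applies to $w_{x_0,r_0}$. By the uniqueness in that lemma, the local triples fit together to one triple $X$ with
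\[
X^{y_0,r_0}=X[w_{x_0,r_0}]+\big(g(y_0)/r_0,\ \log M(x_0,r_0),\ 0\big).
\]
Comparing $w_{x_0,r_0}$ with $W$ gives $[X-X_*]_0\leq C\eta$. At $r=1$ we have $|G|+|\psi|\leq C\eta$. Integration in $r$ then bounds the first two terms of the norm.

Next we compare $w_{x_0,r_0}$ with the function $P$ of Proposition \ref{prop:flat} (iv). The coefficients differ by $O(\delta_1r_0)$, so
\[
\|X[w_{x_0,r_0}]-X[P]\|_{C^4(Q)}\leq C\eta r_0^{1/2}.
\]
The function $P$ depends only on $x_n-l(y)$ and $x_{n+1}$, with $l$ affine. Hence $\p_yX[P]=(\nabla l,0,0)$, and $|\p_yX[P]|_1=0$. Therefore
\[
r_0^{1/2}|(\p_yX)^{y_0,r_0}|_1=r_0^{-1/2}|\p_yX[w_{x_0,r_0}]|_1\leq C\eta .
\]

For \eqref{eq:far} we rescale both $w^0$ and $w^1$ with the center $x_0$ and the factor $M(x_0,r_0)\geq cr_0^2$ which belong to $w^0$. The rescaled solutions and coefficients differ by at most $Cr_0^{-\beta}\eps$. If this quantity is less than $\delta_2/2$, we apply Lemma \ref{lem:local} to them. Otherwise $\eps\geq cr_0^\beta$, and the separate bounds for $X^0$ and $X^1$ suffice. In both cases \eqref{eq:far} follows after increasing $\beta$.
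\end{proof}

\subsection{The nonlinear equation and its linearization}

Fix a smooth function $\chi_0(y,r)$ which equals one on $K_{1/4}$ and vanishes outside $K_{1/2}$. For a small parameter $a\in\R^{n-1}$ let
\[
\Phi(y,r,\theta):=(y+a\chi_0,\ G+r\cos\theta,\ r\sin\theta).
\]
We compute the equation for a function $w$ with $w\circ\Phi=e^\psi U$. The matrix $J:=r^{-1}\cD\Phi$ is affine in $\nabla G$ and $a\otimes\nabla\chi_0$, and it is orthogonal when these vanish. Let $B:=J^{-T}$. Then $r\p_{x_i}=\sum_lB_{il}\cD_l$. We write $B_{ir}=\p_{x_i}r$ for the coefficient of $r\p_r$, and set
\[
T_i:=\sum_lB_{il}(\cD_l+\cD_l\psi),\qquad\Sigma^i:=\sum_j(a^{ij}\circ\Phi)\,T_jU .
\]
Thus $(A\nabla w)\circ\Phi=r^{-1}e^\psi\Sigma$. We define
\[
\cF(a,A,X):=\Big(\sum_i(T_i-B_{ir})\Sigma^i,\ \ \Sigma^{n+1}\big|_{\theta=0}\Big).
\]
The two components are $r^2e^{-\psi}\dv(A\nabla w)\circ\Phi$ and $re^{-\psi}(e_{n+1}\cdot A\nabla w)\circ\Phi$. In particular, $\cF(0,A,X[w])=0$ for our solutions.

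The function $\psi$ enters $\cF$ only through $\cD\psi$. Moreover $\cF$ is built from products, derivatives $\cD$, the inverse of $J$ and the composition $A\circ\Phi$, and $\Phi$ takes values well inside the polydisc. Hence, for $\lambda\in\{1,3\}$ and after complexification, $\cF$ is a bounded holomorphic map into $\cY(K_\lambda)$ on a ball
\begin{equation}\label{eq:ball}
|a|+\|A-A_*\|_\cO+\|X-X_*\|_{\cX(K_\lambda)}<\delta_3 .
\end{equation}

Let $L_*:=D_X\cF(0,A_*,X_*)$. By \eqref{eq:rep}, a variation $Y=(G,\psi,U)$ of $X_*$ corresponds to the variation
\begin{equation}\label{eq:v}
v:=r^\kappa(U+\psi U_*)-Gh
\end{equation}
of $W$. Since $W$ solves the equation and the conormal condition on $\{\theta=0\}$, we obtain
\begin{equation}\label{eq:L}
L_*Y=\big(r^{2-\kappa}\dv(A_*\nabla v),\ \ r^{1-\kappa}e_{n+1}\cdot A_*\nabla v\big|_{\theta=0}\big).
\end{equation}
Let $\cX_0(K_\lambda)$ be the subspace of triples which vanish outside $K_{2\lambda/3}$. They need not vanish at $r=0$.

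\begin{prop}\label{prop:apriori}
For $\lambda\in\{1,3\}$ and $Y\in\cX_0(K_\lambda)$ we have $\|Y\|_\cX\leq C\|L_*Y\|_\cY$.
\end{prop}

The proof is given in Section \ref{sec:app2}. Decreasing $\delta_3$, we infer that
\begin{equation}\label{eq:apriori}
\|Y\|_\cX\leq C\|LY\|_\cY\qquad\mbox{for all }Y\in\cX_0,
\end{equation}
whenever $L$ is an average of derivatives $D_X\cF$ at points of the ball \eqref{eq:ball}. We fix $\eta$ in Lemma \ref{lem:member} much smaller than $\delta_3$.

\begin{lem}\label{lem:stab}
Two solutions as in Proposition \ref{prop:analytic} satisfy $\|X^0-X^1\|_{\cX(K_1)}\leq C\eps$.
\end{lem}

\begin{proof}
Let $Y=(G,\psi,U):=X^1-X^0$ and $L:=\int_0^1D_X\cF(0,A^0,X^0+tY)\,dt$. Then $\|LY\|_{\cY(K_3)}\leq C\eps$. Set $\Psi(\lambda):=\|Y\|_{\cX(K_\lambda)}$. For $1\leq\lambda<\lambda'\leq2$ and $d:=\lambda'-\lambda$, let $\chi(y,r)$ equal one on $K_\lambda$ and vanish outside $K_{\lambda+d/2}$.

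The first component of $LY$ is a combination, with coefficients in $\cA^0$, of
\[
G,\ \nabla G,\ \cD\nabla G,\ \cD\psi,\ \cD^2\psi,\ U,\ \cD U,\ \cD^2U .
\]
The second is a combination of $G,\nabla G,\cD\psi,U,\cD U$ with coefficients in $\cA^1$. Since $\cD\chi$ carries a factor $r$, the commutator of $L$ with $\chi$ involves only $G$, $r\psi$, $rU$ and, in the first component, their first derivatives $\cD$. Applying \eqref{eq:apriori} to $\chi Y$ gives, for some $\beta$,
\[
\Psi(\lambda)\leq Cd^{-\beta}\big(\eps+\|(G,r\psi,rU)\|_{\cA^1(K_{\lambda'})}\big).
\]
Let $0<t\leq1$. On $\{r\geq t\}$ we estimate the last norm by \eqref{eq:far}. On $\{r\leq 4t\}$ the definition of $\cX$ bounds it by $Ct^{1/2}\Psi(\lambda')+C\sup_y|G(y,t)|$. Hence
\[
\Psi(\lambda)\leq Cd^{-\beta}\big(t^{1/2}\Psi(\lambda')+t^{-\beta}\eps\big).
\]
The choice $t=cd^{2\beta}$ gives $\Psi(\lambda)\leq\frac12\Psi(\lambda')+Cd^{-\beta'}\eps$. As $\Psi$ is bounded, the standard iteration lemma \cite[Chapter V, Lemma 3.1]{Gi} yields $\Psi(1)\leq C\eps$.
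\end{proof}

\subsection{Proof of Proposition \ref{prop:analytic}}\label{sec:param}

We work on $K_1$. For small $a$, the map $(y,r)\mapsto(y+a\chi_0,r)$ is a diffeomorphism which is the identity outside $K_{1/2}$. Let $X_a$ be the composition of $X=X[w]$ with it, and let $Y(a):=X_a-X$. This composition fixes $X_*$, and by the chain rule it is bounded on $\cX$. Hence $Y(a)\in\cX_0$ and $\|Y(a)\|_\cX\leq C\eta$. By the definition of $\cF$,
\begin{equation}\label{eq:Ya}
\cF(a,A,X+Y(a))=0,\qquad Y(0)=0 .
\end{equation}
For $|y|\leq1/4$, the first component of $Y(a)$ has the limit $g(y+a)-g(y)$ as $r\to0$. This limit is a bounded linear functional on $\cX$.

\emph{Step 1: Smoothness.} Subtracting \eqref{eq:Ya} at two points and using \eqref{eq:apriori} shows that $a\mapsto Y(a)\in\cX_0$ is Lipschitz. Let $L(a):=D_X\cF(a,A,X+Y(a))$. By Taylor's formula,
\[
L(a)\,\frac{Y(a+te)-Y(a)}t=-D_a\cF(a,A,X+Y(a))\,e+O(t).
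\]
By \eqref{eq:apriori}, the difference quotients are Cauchy in $\cX_0$. So $Y$ is $C^1$ and $L(a)\p_eY=-D_a\cF\,e$. The same argument shows that a solution $Z(a)\in\cX_0$ of $L(a)Z(a)=f(a)$ is $C^\ell$ in $a$ whenever $L$ and $f$ are. By induction $Y$ is smooth, and hence so is $g$.

\emph{Step 2: Analyticity.} Fix a unit vector $e$ and expand
\[
\cF(te,A,X+Y)=\sum_{j,l\geq0}t^j\cF_{jl}[Y,\dots,Y],
\]
where $\cF_{jl}$ is $l$-linear and $\cF_{00}=0$. By Cauchy's estimates $\|\cF_{jl}\|\leq C_0^{j+l+1}$, and each $\cF_{jl}$ is a Lipschitz function of $(A,X)$. By \eqref{eq:Ya}, the Taylor coefficients $Y_\ell$ of $t\mapsto Y(te)$ at $t=0$ satisfy
\begin{equation}\label{eq:rec}
\cF_{01}Y_\ell=-\sum_{(j,l)\neq(0,1)}\ \sum_{\substack{j+\ell_1+\dots+\ell_l=\ell\\ \ell_i\geq1}}\cF_{jl}[Y_{\ell_1},\dots,Y_{\ell_l}] .
\end{equation}
All indices $\ell_i$ on the right are less than $\ell$. By \eqref{eq:apriori} and induction, $\|Y_\ell\|_\cX\leq\xi_\ell$, where $\xi(t)=\sum_{\ell\geq1}\xi_\ell t^\ell$ solves
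\[
\xi=C\sum_{(j,l)\neq(0,0),(0,1)}C_0^{j+l+1}t^j\xi^l .
\]
By the scalar implicit function theorem, this series converges near $t=0$. Hence $\|Y_\ell\|_\cX\leq C^{\ell+1}$, which gives $|\p_e^\ell g|\leq C^{\ell+1}\ell!$ in $B''_{1/4}$.

\emph{Step 3: Stability.} We subtract the equations \eqref{eq:rec} for two solutions. By Lemma \ref{lem:stab}, the maps $\cF_{jl}$ differ by at most $C_{jl}\eps$. So \eqref{eq:apriori} and induction give $\|Y_\ell^0-Y_\ell^1\|_\cX\leq C_\ell\eps$. Lemma \ref{lem:stab} also gives $|g^0-g^1|\leq C\eps$. This proves \eqref{eq:stab}. \qed

\section{Rough Coefficients and Inhomogeneities}\label{sec:rough}

In this section we transfer Proposition \ref{prop:analytic} to general data.

\subsection{Removing an analytic inhomogeneity}

Let $\hat A$, $\hat F$ be holomorphic on a sufficiently large fixed polydisc, with $\hat A$ close to $A_*$ there. By the linear Cauchy-Kovalevskaya theorem, the non-characteristic problem
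\begin{equation}\label{eq:CK}
\dv(\hat A\nabla z+\hat F)=0,\qquad z=e_{n+1}\cdot(\hat A\nabla z+\hat F)=0\ \mbox{ on }\{x_{n+1}=0\},
\end{equation}
has a unique solution with $\|z\|_\cO\leq C\sup|\hat F|$. We apply this bound to the difference of two solutions, after enlarging the polydisc once more. This shows that $z$ is a Lipschitz function of $(\hat A,\hat F)$ for bounded $\hat F$. Adding a constant tangential vector to $\hat F$ does not change $z$.

If $w$ is a solution with data $(\hat A,\hat F)$, then $w-z$ is a solution with data $(\hat A,0)$ and has the same free boundary. For analytic $A$ and $F$, the rescalings $w_k$ at a regular point have data which converge to $(A_*,0)$ on every polydisc. So Proposition \ref{prop:analytic} proves Theorem \ref{thm:1} (v) and Theorem \ref{thm:2} (iii).

\subsection{A pointwise estimate}

Fix an integer $k\geq0$. We assume \eqref{N} and \eqref{D}, where $\delta$, and $\eta$ in Proposition \ref{prop:flat}, are small depending on $k$. For $x_0\in\Gamma'$ and $r\leq1/400$ let
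\[
\Omega(x_0,r):=\osc_k\big(A;B^+_{200r}(x_0)\big)+\frac r{M(x_0,r)}\osc_k\big(F;B^+_{200r}(x_0)\big).
\]

\begin{prop}\label{prop:master}
Let $r_j:=2^{-j}/400$, $|y_0|\leq1/4$ and $x_0=(y_0,g(y_0),0)$. Then
\begin{equation}\label{eq:master}
\osc_{k+1}\big(g;B''_{r_j/8}(y_0)\big)\leq Cr_j^{k+2}+Cr_j\sum_{i=0}^j\Big(\frac{r_j}{r_i}\Big)^{k+1}\Omega(x_0,r_i).
\end{equation}
\end{prop}

\begin{proof}
\emph{Step 1: Comparison solutions.} Let $x_0\in\Gamma'$ and $r\leq1/400$. Let $\tilde A,\tilde F$ be the data \eqref{eq:scale} of $\tilde w:=w_{x_0,r}$. By \eqref{N} and \eqref{eq:ratio}, $|\tilde A-A_*|+|\tilde F|\leq C\delta$ in $B^+_{200}$. Let $\hat A,\hat F$ be best uniform approximations of $\tilde A,\tilde F$ on $B^+_{200}$ by polynomials of degree at most $k$. Since all norms on these polynomials are equivalent, $|\hat A-A_*|+|\hat F|\leq C\delta$ on any fixed polydisc.

Let $z$ solve \eqref{eq:CK}. Then $\tilde w-z$ is a solution with coefficients $\hat A$ and field
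\[
E:=(\tilde A-\hat A)\nabla\tilde w+\tilde F-\hat F,\qquad\|E\|_{L^2(B^+_{100})}\leq C\Omega(x_0,r).
\]
Let $u$ be the solution in $B^+_{100}$ with data $(\hat A,0)$ which agrees with $\tilde w-z$ on the curved boundary. It exists by the Lions-Stampacchia theorem \cite[Chapter II]{KS}. Testing the two variational inequalities against each other gives
\begin{equation}\label{eq:comp}
\|u-(\tilde w-z)\|_{H^1(B^+_{100})}\leq C\Omega(x_0,r).
\end{equation}
In particular, Proposition \ref{prop:analytic} applies to $u$. We denote its free boundary, written in the original coordinates, by $x_n=g_{x_0,r}(y)$. Then $|g_{x_0,r}(y_0)-g(y_0)|\leq4r$.

\emph{Step 2: Neighboring scales.} Let $x_1=(y_1,g(y_1),0)\in\Gamma'$ with $|y_1-y_0|\leq r/8$. By \eqref{eq:ratio} and $\kappa_*<2$, there is $\lambda<1$ such that
\begin{equation}\label{eq:Omega}
\Omega(x_1,r/2)\leq2\lambda\,\Omega(x_0,r).
\end{equation}
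We write the objects of Step 1 for $(x_0,r)$ in the variables and the normalization which belong to $(x_1,r/2)$. We compare them with the objects constructed for $(x_1,r/2)$. Up to a constant tangential vector, the two pairs of polynomials approximate the same data on $B^+_{200}$. So they differ by at most $C\Omega(x_0,r)$, on any fixed polydisc. The same bound follows for the two functions $z$, and by \eqref{eq:comp} for the two functions $u$ in $L^2(B^+_{100})$. Both functions $u$ satisfy the hypotheses of Proposition \ref{prop:analytic}. Hence \eqref{eq:stab} gives
\begin{equation}\label{eq:neigh}
|D^\ell(g_{x_0,r}-g_{x_1,r/2})|\leq C_\ell\,r^{1-\ell}\,\Omega(x_0,r)\qquad\mbox{in }B''_{r/8}(y_1).
\end{equation}

\emph{Step 3: Summation.} Let $|y_0|\leq1/4$. We use \eqref{eq:neigh} with $\ell=0$, first to pass from $(x_0,r)$ to $(x_1,r/2)$, and then at all smaller scales around $x_1$. Since $g_{x_1,2^{-i}r}(y_1)\to g(y_1)$, we obtain from \eqref{eq:Omega} that
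\[
|g_{x_0,r}(y_1)-g(y_1)|\leq Cr\,\Omega(x_0,r)\sum_{i\geq0}\lambda^i\leq Cr\,\Omega(x_0,r)\qquad\mbox{for }|y_1-y_0|\leq r/8 .
\]
Next we use \eqref{eq:neigh} with $x_1=x_0$ and $\ell=k+2$ at the larger scales. Together with Proposition \ref{prop:analytic} at the scale $r_0$, this gives
\[
|D^{k+2}g_{x_0,r_j}|\leq C+C\sum_{i<j}r_i^{-k-1}\Omega(x_0,r_i)\qquad\mbox{in }B''_{r_j/4}(y_0).
\]
Comparing $g$ with the Taylor polynomial of $g_{x_0,r_j}$ of degree $k+1$ proves \eqref{eq:master}.
\end{proof}

\subsection{Proofs of the regularity results}

\begin{proof}[Proof of Theorem \ref{thm:1} (iii) and Theorem \ref{thm:2} (i), (ii)]
Choose $k>s$, and also $k>\sigma$ if $F\neq0$. By Proposition \ref{prop:flat} (iii),
\[
\Omega(x_0,r)\leq Cr^s+Cr^{1+\sigma-\kappa_w(x_0)}\leq Cr^s,
\]
where the second term is absent if $F=0$. Then \eqref{eq:master} gives $\osc_{k+1}(g;B''_r(y_0))\leq Cr^{s+1}$, so $g\in\CC^{s+1}$. In the setting of Theorem \ref{thm:2} (ii) we have $\kappa_w=3/2$. The Schauder and Calder\'on-Zygmund estimates for the Neumann problem give $F\in\CC^{s+1/2}$, so (i) applies.
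\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:1} (iv)]
Let $k=m-1$, and choose $q\in(1,p)$ with $mq>n+1$. Extend $|D^mA|$ by zero, and let $H^q$ be the Hardy-Littlewood maximal function of $|D^mA|^q$. Then $H\in L^p$. By the Sobolev-Poincar\'e inequality,
\[
\Omega(x_0,r)\leq Cr^m\Big(r^{-n-1}\int_{B^+_{200r}(x_0)}|D^mA|^q\Big)^{1/q}\leq Cr^mH(x)\qquad\mbox{for all }x\in B_r^+(x_0).
\]
We average the $p$-th power over the rectangle $\{y=y_0,\ |x_n-g(y_0)|<\frac r2,\ \frac r4<x_{n+1}<\frac r2\}$, and then integrate in $y_0$. This gives
\[
b_i^p:=r_i^{2-mp}\int_{B''_{1/4}}\Omega(x_0,r_i)^p\,dy_0\leq C\int_{\{r_i/4<x_{n+1}<r_i/2\}}H^p .
\]
The layers are disjoint, so $(b_i)\in\ell^p$. The left hand side of \eqref{eq:master} controls the differences $\Delta_\xi^{m+1}g(y_0)$ of order $m+1$ for $|\xi|\leq cr_j$. Hence
\[
r_j^{-(m+1-2/p)}\sup_{|\xi|\leq cr_j}\|\Delta_\xi^{m+1}g\|_{L^p(B''_{1/4})}\leq Cr_j^{2/p}+C\sum_{i\leq j}2^{-2(j-i)/p}\,b_i .
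\]
By Young's inequality, the right hand side is in $\ell^p$ as a sequence in $j$. This is the characterization of $B^{m+1-2/p}_{p,p}$ by differences \cite{Tr}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:drift}]
By \cite[Corollary 1.2]{FR}, $u\in C^{1,\gamma'}(\R^n)$ for some $\gamma'>0$. Let $\bar u$ be its harmonic extension, and set
\[
A:=I+b\otimes e_{n+1}-e_{n+1}\otimes b,\qquad\tilde\varphi:=\varphi+x_{n+1}\,b\cdot\nabla\varphi .
\]
The conormal derivative is $\p_{n+1}-b\cdot\nabla'$, and it annihilates $\tilde\varphi$ on the thin space. So near $x_0$ the function $w:=\bar u-\tilde\varphi$ solves \eqref{eq:main} with $F=A\nabla\tilde\varphi$, and \eqref{eq:F} holds for every $\alpha<1$. Lemma \ref{lem:basic} (ii) gives
\[
cr^{1+\gamma}\leq\sup_{B_r'(x_0)}w\leq C\big(N_w(x_0,2r)+r^2\big).
\]
Thus $x_0$ is regular, and so are all nearby free boundary points. We apply Theorem \ref{thm:2} at each of them.
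\end{proof}

\section{Optimality}\label{sec:opt}

In this section we prove Theorem \ref{thm:3}. Here $W=\Ree(x_n+ix_{n+1})^{3/2}$.

\subsection{Changes of variables}

As in \cite{KRS2}, examples with $F=0$ are obtained by deforming $W$. Let $\Phi$ be an orientation preserving bi-Lipschitz map which preserves the half-space and fixes the origin. Then $W\circ\Phi^{-1}$ is a solution with the symmetric coefficients
\[
A=\frac{D\Phi\,D\Phi^T}{\det D\Phi}\circ\Phi^{-1}.
\]
Its free boundary is $\Phi(\Gamma_W)$, and its vanishing order is $3/2$.

\begin{proof}[Proof of Theorem \ref{thm:3} (i), (ii)]
For (i) we assume $g(0)=0$ and take $\Phi(x)=x+G(x)e_n$ near the origin. If $g\in\CC^{s+1}$, let $G=g(y)$. Then $A$ is a polynomial in $\nabla g(y)$, so $A\in\CC^s$. If $g\in B^{m+1-2/p}_{p,p}$, the trace theorem in codimension two gives $G\in W^{m+1,p}$ with $G(y,0,0)=g(y)$. Subtracting a multiple of $x_n$, we may assume $\p_nG(0)=0$. Since $mp>n+1$, $\Phi$ is a local $C^1$ diffeomorphism and $A\in W^{m,p}$.

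For (ii), let $S$ generate the rotations of the $(x_1,x_n)$-plane, and let
\[
\Phi(x):=\exp\Big(S\int_{|x|}^1\omega(t)\frac{dt}t\Big)x .
\]
This map is bi-Lipschitz and preserves volume. We have $A=TT^T$ with $T(x)=I-\omega(|x|)\,Sx\otimes x/|x|^2$. By concavity, the modulus of continuity of $A$ is $O(\omega)$. The free boundary winds around the origin infinitely often, so it has no tangent plane there.
\end{proof}

\subsection{The gain of three halves of a derivative}

Here the difficulty is to move the free boundary without making $\Delta w$ singular on it. We use an expansion of the kind which appears in \cite{DS1}.

\begin{lem}\label{lem:bump}
Let $\phi\in C_c^\infty(B''_{1/2})$ and $\ell\in\mathbb N$. For small $\eps>0$ there is a solution $w_\eps$ of the thin obstacle problem in $\R^{n+1}_+$ for $\Delta w_\eps=f_\eps$, such that $w_\eps-W$ is supported in $B_1$,
\[
\Gamma_{w_\eps}=\{x_n=\eps\phi(y),\ x_{n+1}=0\},\qquad\|w_\eps-W\|_{C^1}\leq C,\qquad\|f_\eps\|_{C^\ell}\leq C\eps .
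\]
\end{lem}

\begin{proof}
Let $d:=(x_n-\eps\phi)/\sqrt{1+\eps^2|\nabla\phi|^2}$ and $\zeta:=d+ix_{n+1}$. We call $c(y,\eps)\zeta^a\bar\zeta^l$ a \emph{term of degree} $a+l$ if $a\in\mathbb Z+\frac12$, $l$ is a nonnegative integer, and $c$ is real and smooth.

The derivatives of $d$ are polynomials in $d$, and $|\nabla d|=1$ on $\{d=0\}$. Therefore, in the coordinates $(y,\zeta)$, we have $\Delta=4\p_\zeta\p_{\bar\zeta}+\mathcal R$, where $\mathcal R$ maps a term of degree $j$ to a finite sum of terms of degree at least $j-1$. Moreover
\[
\p_\zeta\p_{\bar\zeta}(\zeta^{a+1}\bar\zeta^{l+1})=(a+1)(l+1)\zeta^a\bar\zeta^l,\qquad(a+1)(l+1)\neq0 .
\]
We start from $\zeta^{3/2}$ and cancel the errors degree by degree. This produces a function $P_\eps$, equal to $\zeta^{3/2}$ plus finitely many terms of degree at least $5/2$, such that $\Delta P_\eps$ is a finite sum of terms of degree greater than $\ell+1$. The coefficients of the added terms, and those of $\Delta P_\eps$, vanish if $\eps=0$ or $y\notin\operatorname{supp}\phi$.

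On the thin space, the real part of every term vanishes for $d<0$ and has zero normal derivative for $d>0$. On bounded subsets of the thin space we also have
\begin{align*}
\Ree P_\eps&=d^{3/2}(1+O(\eps))&&\mbox{for }d>0,\\
\p_{n+1}\Ree P_\eps&=-\tfrac32|d|^{1/2}(1+O(\eps))&&\mbox{for }d<0 .
\end{align*}
Let $0\le\chi\le1$ be a radial cut-off function of $(x_n,x_{n+1})$ which equals one for radii up to $1/4$ and vanishes for radii beyond $1/2$. We set $w_\eps:=W+\chi\,(\Ree P_\eps-W)$. Where $\chi$ is not locally constant, $x_n$ and $d$ have the same sign, and $\Ree P_\eps-W$ is $O(\eps)$ with all derivatives. So $w_\eps$ has the stated properties.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:3} (iii)]
Apply Lemma \ref{lem:bump} with $\phi\not\equiv0$ and $\ell>s+1$. Let $r_j:=4^{-j}$ and $x_j:=2r_je_1$ for $j\geq1$. The balls $B_{r_j}(x_j)$ are disjoint. For small $\eps_j$ define
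\[
w:=W+\sum_jr_j^{3/2}\,(w_{\eps_j}-W)\Big(\frac{\cdot-x_j}{r_j}\Big).
\]
This is a $C^1$ solution of the thin obstacle problem for
\[
\Delta w=f:=\sum_jr_j^{-1/2}f_{\eps_j}\Big(\frac{\cdot-x_j}{r_j}\Big).
\]
Its vanishing order at the origin is $3/2$. Its free boundary is the graph of $g=\sum_j\eps_jr_j\phi((\cdot-x_j)/r_j)$. Since $\phi$ is not a polynomial, $\osc_k(g;B''_{r_j}(x_j))\geq c_k\eps_jr_j$ for every $k$.

For $s>\frac12$ we take $\eps_j=cr_j^s$ with $c$ small. Then $|D^if|\leq C|x|^{s-1/2-i}$ for $i\leq\ell$, so $f\in\CC^{s-1/2}$. For $s=\frac12-\frac{n+1}p$ we take $\eps_j=cr_j^s/j$. The $L^p$ norm of the $j$-th summand of $f$ is then at most $C/j$, so $f\in L^p$. In both cases the origin is regular, and $g\notin\CC^{s'+1}$ near it for any $s'>s$.
\end{proof}

For integer $s$, the derivative $D^{s+1}g$ in this example is discontinuous at the origin. So the Zygmund class in Theorem \ref{thm:2} cannot be replaced by $C^{s+1}$. In particular, the case $\gamma=1/2$ of \cite[Theorem 2 (ii)]{KRS2} has to be read in the Zygmund sense.

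\section{Appendix}\label{sec:app}

It remains to prove the two linear results.

\subsection{Proof of Lemma \ref{lem:lin}}\label{sec:app1}

\emph{Step 1: Two-dimensional solutions.} Let $v$ be independent of $y$. Then $v=\Imm f(\zeta)$ with $f$ holomorphic in the upper half-plane. The boundary conditions say that $f'$ is real on the negative axis and that $\gamma_0f'$ is real on the positive axis. By \eqref{eq:kappa}, $(-\zeta)^{1-\kappa}f'$ is real on both, so it extends holomorphically to $\mathbb C\setminus\{0\}$. Since $f'\in L^2_{loc}$, its pole at the origin has order at most one. Hence
\[
v=\sum_{j\geq-1}c_j\Imm(-\zeta)^{\kappa+j},
\]
and the growth bound forces $c_j=0$ for $\kappa+j>\mu$. The first two terms are multiples of $h$ and $W$.

\emph{Step 2: Proof of (i).} By difference quotients and Caccioppoli's inequality, $\p_{y_j}v$ solves \eqref{eq:lin} with growth exponent $\mu-1$. A solution with negative exponent vanishes, because its modulus is a subsolution. Thus $\p_y^3v=0$. Next, $\p_y^2v$ is independent of $y$ and has exponent less than $\kappa-1$, so it vanishes by Step 1. In the same way $\p_{y_j}v=c_jh$. Then $v-\sum_jc_jZ_j$ is independent of $y$, so it lies in $\operatorname{span}\{h,W\}$. If $\mu<\kappa$, the coefficients of $Z_j$ and $W$ vanish.

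\emph{Step 3: Proof of (ii).} By (i), $\cV$ is invariant under dilations. It depends continuously on $A_0$, and its elements satisfy
\begin{equation}\label{eq:Vgrowth}
N_V(Rr)\leq CR^{\kappa+1/2}N_V(r)\qquad\mbox{for }R\geq1,\ r>0.
\end{equation}
Suppose that (ii) fails along a sequence $(A_{0,k},v_k)$ with $N_{v_k}(1/2)=1$. Let $\mu_k:=\kappa_k+3/4$ and $d_k(r):=\inf_{V\in\cV_k}N_{v_k-V}(r)$. Then there are $r_k\to0$ such that $r^{-\mu_k}d_k(r)$ attains its maximum over $[r_k,1/2]$ at $r_k$, and $d_k(r_k)>0$. Let $V_k$ be optimal at the radius $r_k$, and set $u_k:=(v_k-V_k)(r_k\,\cdot)/d_k(r_k)$.

Then $N_{u_k}(1)=1$, and $u_k$ is orthogonal to $\cV_k$ in $L^2(B_1^+)$. For $2^i\leq1/(2r_k)$, let $V^i\in\cV_k$ be the best approximation of $u_k$ at the radius $2^i$. We have $V^0=0$ and $N_{u_k-V^i}(2^i)\leq2^{i\mu_k}$, hence $N_{V^{i+1}-V^i}(2^i)\leq C2^{i\mu_k}$. Summing with the help of \eqref{eq:Vgrowth} gives $N_{u_k}(R)\leq CR^{\mu_k}$ for $1\leq R\leq1/(4r_k)$. A subsequence of $u_k$ converges in $L^2_{loc}$ to a global solution of \eqref{eq:lin}. By (i) the limit lies in $\cV$. It is also non-zero and orthogonal to $\cV$, which is a contradiction. \qed

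\subsection{Proof of Proposition \ref{prop:apriori}}\label{sec:app2}

We extend $Y=(G,\psi,U)$ by zero to all $y\in\R^{n-1}$ and $r>0$, and take all suprema over this set. The function $v$ from \eqref{eq:v} vanishes for $\theta=\pi$. Since $U=0$ for $\theta\in\{0,\theta_0\}$, it determines $Y$ by
\[
G=-\frac vh\Big|_{\theta=\theta_0},\qquad\psi=\frac{v+Gh}W\Big|_{\theta=0},\qquad U=r^{-\kappa}(v+Gh)-\psi U_* .
\]
Hence, by \eqref{eq:L} and the Schauder estimates, we have the following fact. If $Y_k$ converges locally uniformly in $\{r>0\}$ and $L_*Y_k\to0$ locally in $C^{0,1/2}\times C^{1,1/2}$, then $Y_k$ converges locally in $C^{2,1/2}$. Moreover, $L_*$ commutes with $\p_y$ and with the rescalings, and it annihilates the constant triples $(c,c',0)$. These correspond to $v=c'W-ch$.

\emph{Step 1: Tangential derivatives.} We claim that
\begin{equation}\label{eq:A}
[Y]_1\leq C\|r^{1/2}L_*Y\|_{\cE^0\times\cE^1}
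\end{equation}
for all triples with $U=0$ for $\theta\in\{0,\theta_0,\pi\}$ and $[Y]_1<\infty$. Otherwise there are $Y_k$ with $[Y_k]_1=1$ for which the norm on the right tends to zero. Both sides are invariant under $Y\mapsto r_0^{1/2}Y^{y_0,r_0}$, so we may assume that $|Y_k|_1\geq1/2$. Since $|\nabla G_k|\leq Cr^{-1/2}$, we may subtract a constant from $G_k$ to achieve $|G_k|\leq C|x|^{1/2}$. We also have $|\psi_k|+|U_k|\leq Cr^{-1/2}$.

A subsequence converges locally in $C^{2,1/2}$ to some $Y$ with $L_*Y=0$ and $|Y|_1\geq1/2$. The corresponding function $v$ satisfies
\[
|v|+r|\nabla_xv|\leq Cr^{\kappa-1}|x|^{1/2}.
\]
Since $\kappa>1$, it lies in $H^1_{loc}$ and solves \eqref{eq:lin}. Lemma \ref{lem:lin} (i) gives $v\in\R h$. So $Y=(c,0,0)$ and $|Y|_1=0$, a contradiction.

Applying \eqref{eq:A} to $\p_yY$, we obtain $[\p_yY]_1\leq C\|L_*Y\|_\cY$ for $Y\in\cX_0$.

\emph{Step 2: The remaining terms.} We claim that for $Y\in\cX_0$
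\begin{equation}\label{eq:B}
[Y]_0\leq C\big(\|L_*Y\|_{\cE^0\times\cE^1}+[\p_yY]_1\big).
\end{equation}
Otherwise there are $Y_k\in\cX_0$ with $[Y_k]_0=1$ for which both terms on the right tend to zero. Choose $(y_k,r_k)$ such that $\tilde Y_k:=Y_k^{y_k,r_k}$ satisfies $|\tilde Y_k|_0\geq1/2$. By the support condition, $r_k\leq4$. We subtract constants so that $\tilde G_k(0,0)=\tilde\psi_k(0,1)=0$. Integrating $\p_r\p_yG_k$ from $r=2$ gives $|\p_y\tilde G_k|\leq C[\p_yY_k]_1$. Also
\[
|\p_y\tilde\psi_k|+|\p_y\tilde U_k|\leq C(r_k/r)^{1/2}[\p_yY_k]_1 .
\]
So a subsequence of $\tilde Y_k$ converges locally in $C^{2,1/2}$ to a triple $Y$ which is independent of $y$. It satisfies $L_*Y=0$ and $|Y|_0\geq1/2$, as well as $|G|\leq Cr$, $|\psi|\leq C|\log r|$ and $|U|\leq C$. Therefore
\[
|v|+r|\nabla_xv|\leq Cr^\kappa(1+|\log r|).
\]
Lemma \ref{lem:lin} (i) gives $v\in\operatorname{span}\{h,W\}$. So $Y=(c,c',0)$ and $|Y|_0=0$, a contradiction.

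Finally, integration from $r=2$ gives $\|G\|_{L^\infty}+\|r^{1/2}\psi\|_{L^\infty}\leq C[Y]_0$ for $Y\in\cX_0$. Together with \eqref{eq:A} and \eqref{eq:B}, this proves the proposition. \qed

\end{document}
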